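\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fb}{\mathfrak b}

\title[Hydrodynamic limit past shocks for nonlinear VPFP systems]{The hydrodynamic limit past shocks for nonlinear Vlasov--Poisson--Fokker--Planck systems in one dimension}
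\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-dimensional Vlasov--Poisson--Fokker--Planck system with friction and a strong Fokker--Planck relaxation whose drift aligns velocities. If the alignment range is proportional to the mean free path, solutions with large, ill-prepared data converge strongly, along subsequences and for all times, to entropy solutions of the isothermal Euler--Poisson system. Shocks and vacuum are allowed. For purely local alignment the same holds as long as the bulk velocities stay uniformly bounded. The proof combines corrected kinetic entropies, a nonlinear hypocoercivity estimate, and a reduction of unbounded Young measures by Loewner's theorem.
\end{abstract}

\maketitle

\section{Introduction}

This paper treats the fluid limit of the nonlinear Vlasov--Poisson--Fokker--Planck (VPFP) system after the limiting flow has lost its regularity. Let $f=f(t,x,v)\ge0$ have unit mass on $\T\times\R$, and put $\rho=\int f\,dv$, $\rho u=\int vf\,dv$. The system is
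\begin{equation}\label{kin}
\begin{aligned}
&\pa_tf+v\pa_xf+\pa_v\big((E-\mu v)f\big)=\frac1\e\,\pa_v\big(\pa_vf+(v-\tilde u)f\big),\\
&E=-\pa_x(V+\Phi),\qquad -\pa_x^2\Phi=\iota(\rho-1).
\end{aligned}
\end{equation}
Here $\mu\ge0$, $\iota\in\R$, $V\in W^{2,\infty}(\T)$, and $\e>0$ is the Knudsen number. Fix an even $K\in C^1(\R)$ with
\[
\int K=1,\qquad |K'|\le CK,\qquad C^{-1}\jb x^{-n}\le K\le C\jb x^{-n}\quad\text{for some }n\ge8,
\]
where $\jb x=(1+x^2)^{1/2}$. Set $K_\e=\e^{-1}K(\cdot/\e)$, $\bar\rho=K_\e*\rho$ and $\bar u=K_\e*(\rho u)/\bar\rho$. We consider two alignment velocities:
\[
\text{(N)}\quad \tilde u=K_\e*\bar u,\qquad\qquad\qquad \text{(L)}\quad \tilde u=u .
\]
Case (L) is the local operator of \cite{KMT15,CCJ,CCP}; there $K$ is only an auxiliary kernel. Case (N) is the momentum-conserving form \cite{Shv} of Motsch--Tadmor alignment \cite{MT}, and its collision term is the hyperbolic rescaling of one fixed operator. Since $K$ may be dilated, the range in (N) can be any fixed multiple of the mean free path, however small. For the passage from nonlocal to local alignment see \cite{KMT14}.

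\subsection{Formal derivation}
In both cases the right-hand side of \eqref{kin} conserves total mass and momentum, and it drives $f$ towards $\rho(2\pi)^{-1/2}e^{-(v-u)^2/2}$. Inserting this profile in the first two moment equations gives the isothermal Euler--Poisson system
\begin{equation}\label{euler}
\pa_t\rho+\pa_x(\rho u)=0,\qquad \pa_t(\rho u)+\pa_x(\rho u^2+\rho)=\rho(E-\mu u),
\end{equation}
with $E$ as in \eqref{kin}. The $H$-theorem becomes
\begin{equation}\label{ent}
\pa_t\mathcal E+\pa_x\big((\mathcal E+\rho)u\big)\le\rho u(E-\mu u),\qquad \mathcal E=\tfrac12\rho u^2+\rho\log\rho .
\end{equation}

\subsection{Literature review}
The Euler limit for Fokker--Planck alignment has been proved by relative entropy, for as long as the fluid solution is smooth \cite{KMT15,CCJ,Shv,CK}; see also \cite{BV}. Carrillo, Choi and Peng \cite{CCP} use the same method for the large friction limit. They point out that \eqref{euler} is the natural intermediate system, but that a uniform Lipschitz bound on its velocity is not available. Smoothness is a real restriction: without forces, even small periodic data form shocks \cite{Lax}.

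Past shocks, large data can be treated for BGK models that carry a kinetic version of every convex entropy \cite{BB}, and for certain semilinear relaxation systems \cite{Tza}. The first structure is absent from \eqref{kin}, whose equilibria are Gaussian and whose only known entropy is the physical one. For the Boltzmann equation, limits to Riemann solutions of small amplitude are obtained in \cite{CKK}.

On the fluid side, compensated compactness \cite{Tar,DiP} gives the inviscid limit of the Navier--Stokes equations for pressures that are superlinear near vacuum \cite{CP,SS,CCYZ}. For the isothermal pressure, entropy solutions were constructed in $BV$ by Nishida \cite{Nis}, and in $L^\infty$ by Huang--Wang \cite{HW} and LeFloch--Shelukhin \cite{LS}.

\subsection{Contribution}
We derive \eqref{euler}--\eqref{ent} from \eqref{kin} without assuming anything about the limit. We know of no earlier large-data result past shocks for a Fokker--Planck operator with Maxwellian equilibria. There are three steps.

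First, \eqref{euler} has the entropies $\rho^pe^{au}$ with $p(p-1)=a^2$, which were used in \cite{HW}. Their kinetic counterparts $\int f^pe^{av}dv$ are transported, but their production has a term linear in the distance to equilibrium. For small $a$ we cancel it by a corrector of size $a^3$. What remains is dissipative, for arbitrarily large $f$.

Second, we control oscillations at the scale $\e$ by a two-point functional. It is a nonlinear version of the mixed term of hypocoercivity \cite{Vil,DMS}, in the form of an interaction potential \cite{Bony}.

Third, these entropies are available only for small $a$, and the Young measure has unbounded support. We observe that Tartar's relation makes a Loewner kernel positive. This provides the analytic continuation in $a$ which \cite{HW} obtained from an $L^\infty$ bound.

\subsection{Notation}
Functions on $\T$ are extended periodically. In a multiple integral over positions, one variable runs over a period and the others over $\R$. The norm $\|\cdot\|$ is that of $L^2(\R_v)$, and $\boldsymbol\delta$ is the Dirac mass at $0$. In Sections \ref{s2}--\ref{s5}, the constants $C$, the small constants $\kappa>0$, and those in $\ls$ and $\approx$ depend only on $K$ and on the bound $u_*$ below. They are independent of $\e$, $a$ and $f$.

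\subsection{Main result}
Fix $\sigma>0$. We take nonnegative $f_0^\e\in L^\infty$ of unit mass with
\begin{equation}\label{data}
\sup_\e\iint\big((f_0^\e)^{1+\sigma}+e^{\sigma|v|}f_0^\e\big)\,dxdv<\infty .
\end{equation}

\begin{definition}
A weak solution on $[0,T]$ is a distributional solution $f\ge0$ of \eqref{kin} with datum $f_0^\e$, such that $f\in L^\infty$, $e^{\sigma|v|}f\in L^\infty(0,T;L^1)$ and $\pa_v\sqrt f\in L^2$. No uniformity in $\e$ is required.
\end{definition}

In case (N) we have $\bar\rho\ge\kappa\e^{n-1}$. So $\tilde u$ is bounded and depends in a locally Lipschitz way on $(\rho,\rho u)\in L^1$, and the usual fixed point argument gives a unique global weak solution. For case (L) see \cite{KMT13,CCJ}.

\begin{theorem}\label{main}
Let $T>0$, and let $f^\e$, $\e\to0$, be weak solutions with data satisfying \eqref{data}. Assume one of the following:
\begin{itemize}
\item[(i)] $\tilde u$ is given by {\rm(N)};
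\item[(ii)] $\tilde u$ is given by {\rm(L)}, and $|u^\e|\le u_*$ on $\{\rho^\e>0\}$ with $u_*$ independent of $\e$.
\end{itemize}
Then, along a subsequence and for every $k\ge0$,
\[
\jb v^kf^\e\longrightarrow\jb v^k\frac{\rho}{\sqrt{2\pi}}\,e^{-(v-u)^2/2}\qquad\text{in }L^1((0,T)\times\T\times\R).
\]
The pair $(\rho,\rho u)$ is a weak solution of \eqref{euler}, its datum is the weak limit of $(\rho_0^\e,\rho_0^\e u_0^\e)$, and it satisfies \eqref{ent} in $\mathcal D'((0,T)\times\T)$. If also $\iint f_0^\e(\log(\sqrt{2\pi}f_0^\e)+v^2/2)\to\int\mathcal E|_{t=0}$, then \eqref{ent} holds with its initial term.
\end{theorem}

\begin{remark}
Part (i) is unconditional, and a diagonal argument gives one subsequence for all $T$. Part (ii) is conditional. It needs no upper or lower bound on the density and no regularity, but we have not been able to remove the bound on $u^\e$. Uniqueness of the limit is not claimed.
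\end{remark}

\subsection{Organization of paper}
Section \ref{s2} introduces the weighted entropies and the quantities they control. Section \ref{s3} proves coercivity in velocity, and Section \ref{s4} treats oscillation and concentration in space. These are combined into a uniform estimate in Section \ref{s5}. Theorem \ref{main} is proved in Section \ref{s6}.

\section{Preliminaries}\label{s2}

In Sections \ref{s2}--\ref{s5} we use $\e$ as the unit of length and time. The collision rate is then $1$, the kernel is $K$, and the force is $\e(E-\mu v)$. The force is left out until Section \ref{s53}, where we collect its contributions.

\subsection{Weighted entropies}
Let $a>0$ be small; negative $a$ is covered by the reflection $(x,v)\mapsto(-x,-v)$. Define
\[
p(p-1)=a^2,\quad p>1,\qquad \delta=p-1\approx a^2,\qquad \xi=a/p,
\]
\[
g=f^pe^{av},\qquad h=g/p,\qquad \gamma=\sqrt g,\qquad G=\int g\,dv .
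\]
For $H=H(f,v)$ with $H(0,v)=0$, and $c\in\R$, put
\begin{equation}\label{coll}
\cC_c[H]=\int H_f\,\pa_v\big(f_v+(v-c)f\big)dv=\int\big(-H_{ff}f_v^2+H_{vv}-(v-c)H_v+fH_f-H\big)dv .
\end{equation}
Subscripts on $H$ are partial derivatives. Collisions produce $\int H\,dv$ at the rate $\cC_{\tilde u}[H]$. For fixed $\e$, both $f$ and $\tilde u$ are bounded, $f_v\in L^2$, and $(\pa_t+v\pa_x)f\in L^2_{t,x}H^{-1}_v$. So this chain rule, and its version for two copies of $f$, follow by mollification and a cut-off in $v$.

A \emph{state} is a pair $U=(R,c)\in\R^2$. With $z=v-c$ we associate to it
\[
M_U=e^{R-z^2/2},\quad N_U=M_U^{p/2}e^{av/2},\quad m_U=e^Rm(z),\quad w(U)=e^{\delta R+ac},\quad \eta(U)=e^Rw(U).
\]
Here $m(z)=m_0\jb z^{-20}$, with $m_0$ so large that $\log m+z^2/2\ge2+z^2/4$. Vacuum corresponds to $R=-\infty$. The substitution $f\mapsto e^{-R}f(\cdot+c)$ divides $g$ by $\eta(U)$ and turns $U$ into $0$. We call it \emph{normalizing} $U$, and then write $M,N$ for $M_0,N_0$.

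The function $M^pe^{az}$ is a Gaussian with mean $\xi$ and variance $1/p$, and $\xi^2+1/p=1$. Therefore, with $\alpha_0=p^{-1/2}e^{\delta/2}=1+O(a^4)$,
\begin{equation}\label{chi}
\alpha:=\alpha_0(1+\xi z),\qquad \chi:=\alpha-M^\delta e^{az},\qquad \int z^i\chi M\,dz=0\quad(i=0,1,2).
\end{equation}
Taylor expansion in $az$ gives $|\chi^{(i)}|\ls a^3\jb z^{3-i}$ for $i\le3$.

When $U=0$ and $z\ge0$, either $f^\delta\ge e^{-az/2}$ or $f\le e^{-z/(2a)}$. Hence
\begin{equation}\label{right}
fe^{az/2}\le g+e^{-z}\qquad(z\ge0).
\end{equation}

\subsection{Distance to a Maxwellian}
With $e=\gamma-N_U$, define $\cD(f|U)=\int\fd\,dv$, where $\fd=e_v^2+\fd_0$ and
\[
\fd_0=\jb ze^2+\jb z^2\min(N_U,|e|)^2+\jb z\,w(U)\min\Big(|f-M_U|,\frac{|f-M_U|^2}{m_U}\Big).
\]
Also put $\cI(f|U)=\int\big(\gamma_v^2+\jb z(g+w(U)f)\big)dv$. Write $\eta,w,\cD,\cI$ for the values at $U$. The triangle and Cauchy--Schwarz inequalities give
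\begin{gather}
\eta+\cD\approx\eta+\cI,\qquad \int\jb z\big(w|f-M_U|+|g-N_U^2|\big)dv\ls\sqrt{\eta\cD}+\cD,\label{b1}\\
w\int\jb z^{6}\min(|f-M_U|,m_U)\,dv\ls\min(\eta,\sqrt{\eta\cD}),\label{b2}\\
\cD(f|U')\ls\cD+\eta|U-U'|^2\qquad\text{if }|U-U'|\le1.\label{b3}
\end{gather}
Since $N_{U'}/N_U$ is the exponential of an affine function, for $\eta(U')\le\eta(U)$ we have
\begin{equation}\label{gauss}
\|N_U-N_{U'}\|_{H^1}^2\approx\|N_U-N_{U'}\|^2_{L^2(|z|\le1)}\approx\eta(U)\min(1,|U-U'|^2).
\end{equation}

\subsection{Pairs of points}
Let $\bar U(y)=(\bar R,\bar u)$ with $\bar R=\log(\bar\rho/\sqrt{2\pi})$. The corresponding functions are denoted $\bar M,\bar N,\bar w,\bar\eta$. For a pair $(x,y)$ set $c(x,y)=\bar u(y)$ in case (N), and $c(x,y)=u(x)$ in case (L). Put
\[
U(x,y)=\big(\log(\rho(x)/\sqrt{2\pi}),\,c(x,y)\big),\qquad j(x,y)=\int(v-c(x,y))f(x,v)\,dv .
\]
In both cases $|c(x,y)-\bar u(y)|\ls1$, and
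\begin{equation}\label{mean}
\tilde u(x)=\int K(x-y)c(x,y)\,dy,\qquad \int K(x-y)j(x,y)\,dx=0 .
\end{equation}
Let $\Lambda=\exp(a^{-1/2})$. In case (N), a pair is \emph{dense} if $\rho(x)\ge\Lambda\bar\rho(y)$. In case (L) no pair is dense. Define
\[
D(x,y)=\begin{cases}\cD(f(x)|U(x,y))&\text{if not dense},\\ \cI(f(x)|\bar U(y))&\text{if dense},\end{cases}
\qquad X(x,y)=D(x,y)+\cD(f(x)|\bar U(y)).
\]
Let $F(x,y)=\bar w(y)\,j_-\one_{\{w(U(x,y))\le\bar w(y)/2\}}$, which vanishes in case (L). We write
\[
\av A=\iint K(x-y)A(x,y)\,dxdy,\qquad X(y)=\int K(x-y)X(x,y)\,dx .
\]
Finally, with $K_1$ the probability density proportional to $\jb x^{-7/2}$,
\[
O=\iint K_1(x-x')\|\gamma(x)-\gamma(x')\|^2\,dxdx' .
\]
We often use $K*K\ls K\ls K_1$ and $K_1*K_1\ls K_1$.

\begin{lemma}\label{pairs}
We have $\av X\ls\av{D+F}+O$. Moreover, let $\Delta(y,y')=\min(s,s^2)$ with $s=|\bar u(y)-\bar u(y')|$. Then for all $x,y,y'$,
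\begin{equation}\label{du}
G(x)\Delta(y,y')\ls X(x,y)+X(x,y').
\end{equation}
\end{lemma}

\begin{proof}
Fix $y$, normalize $\bar U(y)$, and let $dP=K(x-y)dx$. Dense pairs satisfy $X\ls D$. For the other pairs we claim
\[
\cD(f|\bar U)\ls D+F+\|N_U-\bar N\|^2 .
\]
If $|U|\le1$, this is \eqref{b3}. Otherwise $1+\eta(U)\ls\|N_U-\bar N\|^2$, and by \eqref{b1} it remains to bound $\int\jb vf$. If $w(U)\ge1/2$, this integral is $\ls\cI(f|U)$. If not, then $\rho\ls1$. We write $\int|v|f=2\int v_+f-\int vf$ and use \eqref{right}, together with $-\int vf\ls1+F$. The claim follows.

Choose $U_0=(R_0,c_0)$ among the non-dense $U(x,y)$, with density $\rho_0$, such that
\[
Y:=\int_{\text{not dense}}\|N_U-N_{U_0}\|^2dP+\int_{\text{dense}}D\,dP\ls\iint\|\gamma(x)-\gamma(x')\|^2dPdP+\int D\,dP .
\]
It suffices to show $\|N_{U_0}-\bar N\|^2\ls Y$. Since $P(\rho\le4\bar\rho)\ge3/4$, we have $\eta(U_0)\ls1+Y$, which settles the case $Y\ge1$. If $Y\le1$, then \eqref{gauss} gives $|\rho-\rho_0|+\rho|c-c_0|\ls d+d^2$, where $d=\|N_U-N_{U_0}\|$. Dense pairs contribute $\int(1+\rho)dP\ls Y$. Averaging gives $|\bar\rho-\rho_0|+|\bar u-c_0|\ls\sqrt Y$, as required. Now integrate in $y$.

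For \eqref{du}, note that $\|\bar N(y)-\bar N(y')\|^2\ls X(x,y)+X(x,y')$. If $s\le1$, use $G\ls\bar\eta(y)+X(x,y)$ and \eqref{gauss}. If $s\ge1$, use $Gs\le\int(|v-\bar u(y)|+|v-\bar u(y')|)g\,dv$, \eqref{b1} and \eqref{gauss}.
\end{proof}

\section{Coercivity in velocity}\label{s3}

\subsection{The corrector}
Fix a smooth $\theta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define $P$ by $P(0)=0$ and $P'(s)=\int_s^\infty\delta t^{\delta-1}\theta(t)dt$. For $s\le1$ we have $P'(s)=\theta_*-s^\delta$, with $1\le\theta_*\le1+C\delta$. Put
\[
k=\frac{\chi}{\theta_*m^\delta-M^\delta},\qquad \Gamma^0(f,z)=k\,m^pP(f/m),\qquad \Gamma^U(f,v)=\eta(U)\Gamma^0(e^{-R}f,v-c).
\]
Thus $\Gamma^0_f(M,z)=\chi(z)$, and $\Gamma^0$ does not depend on $f$ for $f\ge2m$. We write $Z=az$.

\begin{lemma}\label{klem}
For small $a$ we have $|k^{(i)}|\ls a\jb z^{1-i}m^{-\delta}$ for $i\le3$, and $k\le0$ for $Z\le-1$. Moreover $k\le\bar\kappa e^{Z}$ with an absolute constant $\bar\kappa<1/2$.
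\end{lemma}

\begin{proof}
For $|Z|\le1$ the denominator of $k$ is $\gs\delta\jb z^2$, and its $i$-th derivative is $O(\delta\jb z^{2-i})$. For $|Z|\ge1$, $k$ equals $\alpha/(\theta_*m^\delta)$ up to relative errors that are Gaussian in $Z$. This gives the derivative bounds, and the other claims when $|Z|$ is small or large. On compact sets of $Z\ne0$, as $a\to0$,
\[
k\to\frac{1+Z-e^{Z-Z^2/2}}{1-e^{-Z^2/2}}\qquad\text{in }C^2 \text{ as a function of }Z.
\]
The limit is negative for $Z<0$. It is less than $e^Z/2$ for $Z>0$, because $e^Z+e^{Z-Z^2/2}>2(1+Z)$.
\end{proof}

The derivatives of $(s\pa_s)^iP$ are $O(\delta\log(4/s))$ on $(0,2)$. Let $\Gamma'$ be obtained from $\Gamma^0$ by applying $\pa_z$ and $f\pa_f$ at most three times. Since $\log(m/M)\ls\jb z^2$, we get
\begin{equation}\label{Gam}
|\Gamma'|\ls a^3\jb zm,\qquad|\Gamma'(f,z)-\Gamma'(M,z)|\ls a^3\jb z^3\min(|f-M|,m).
\end{equation}

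Fix a reference state $U=(R,c)$. Put $\omega=f^{p/2}$, $\omega_0=M_U^{p/2}$ and
\[
\cJ=\frac{4\delta}{p^2}\int e^{av}(\omega-\omega_0)_v^2\,dv .
\]
Given $H$, write $H_{ff}f_v^2=A(\omega,v)\omega_v^2$ and $B=\int_0^\omega A$. For $h$ we have $A=4\delta e^{av}/p^2$, and for $\Gamma^0$ we have $A=-4\delta k\theta(f/m)/p^2$. Expand $\omega_v^2$ around $\omega_0'$ in \eqref{coll} and integrate the cross term by parts. Since $\cC_c$ vanishes at $f=M_U$,
\begin{equation}\label{split}
-\cC_c[H]=\int A\,(\omega-\omega_0)_v^2\,dv+\int\cW[H]\,dv,
\end{equation}
where $\cW[H]$ is the value at $\omega$ minus the value at $\omega_0$ of
\[
-2\pa_v(B\omega_0')-A\omega_0'^2-H_{vv}+zH_v-fH_f+H .
\]
Here $\pa_v$ is taken at fixed $\omega$. Set $\cR(U')=\int\cW[\Gamma^{U'}]dv$.

\begin{lemma}\label{pert}
Let $U'=(R',c')$, $\eta=\eta(U)$ and $\cD=\cD(f|U)$. Then $|\cR(U)|\ls a^3\sqrt{\eta\cD}$, and
\begin{align}
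-\cC_c[\Gamma^{U'}]&\ge-\bar\kappa\cJ+\cR(U)-Ca^3|U-U'|\sqrt{\eta\cD}\qquad\text{if }|U-U'|\le1,\label{p1}\\
-\cC_c[\Gamma^{U'}]&\ge-\bar\kappa\cJ-Ca^3\big(\eta(U')\jb{c-c'}+\eta\big)\qquad\text{for all }U,U'.\label{p2}
\end{align}
In \eqref{p2} one may take $R=-\infty$, that is, $\omega_0=0$ and $\eta=0$.
\end{lemma}

\begin{proof}
Normalize $U$ and let $|U'|\le1$. By \eqref{Gam}, both $\cW[\Gamma^{U'}]$ and its gradient in $U'$ are bounded by
\[
Ca^3\big(\jb z^4\min(|f-M|,m)+e^{-z^2/8}|e|\big).
\]
The second term accounts for the parts containing $\omega_0'$. Now \eqref{b2}, \eqref{split} and $k\le\bar\kappa e^Z$ give the bound on $\cR(U)$ and \eqref{p1}.

For \eqref{p2}, normalize $U'$ instead. In \eqref{coll}, the terms without $f_v$ are $O(a^3\jb c)$ by \eqref{Gam}. Discard the positive part of $A$. For the negative part use
\[
A_-\omega_v^2\le A_-(\omega-\omega_0)_v^2+2A_-\omega_v\omega_0' .
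\]
The first term integrates to at most $\bar\kappa\cJ$. After integration by parts, the second is bounded by
\[
Ca^3\int_{av\ge-1}\jb vm^{1-p/2}(|\omega_0'|+|\omega_0''|)\,dv\ls a^3\sqrt\eta .\qedhere
\]
\end{proof}

\subsection{The basic inequality}
Normalize $U$. If $|z|\ge1$ and $z\log(g/f)\ge az^2/2$, then
\begin{equation}\label{good}
\xi z(g-\alpha_0f)\gs\min(a^2z^2,a|z|)(f+g)\gs\delta|z|(f+g).
\end{equation}

\begin{proposition}\label{coer}
Let $a$ be small and $\int f\,dv=\int M_U\,dv$. Then
\[
-\cC_c[h]-\bar\kappa\cJ+\cR(U)-\alpha_0\xi\,w(U)\int(v-c)f\,dv\ \ge\ \kappa\delta\,\cD(f|U).
\]
\end{proposition}

\begin{proof}
Normalize $U$. By \eqref{split}, the left-hand side equals $(1-\bar\kappa)\cJ+\int W\,dz$, where $W=\cW[H]$ and $H=h+\Gamma^0-\alpha f$. We first show that, for a large absolute constant $L_0$,
\begin{align}
W&\ge\kappa\delta\,\fd_0-C\delta f^{5/4}\one_{\mathcal S}&&\text{for }|z|\ge L_0,\label{W1}\\
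W&\ge-C\delta(1+f^{5/4})&&\text{for }|z|\le L_0,\label{W2}\\
W&=\delta\big(z^2-2+o(1)\big)(\omega-\omega_0)^2&&\text{as }a\to0,\text{ for bounded }z\text{ and }f.\label{W3}
\end{align}
Here $\mathcal S=\{z\le-L_0,\ \delta\log f>a|z|/2\}$.

\emph{Step 1: $f\le m$.} In this region $H_f=\psi\,(f^\delta-M^\delta)$ with $\psi=e^{az}-k$. So $W$ is a combination of $\omega^2-\omega_0^2$, $f-M$ and $\omega-\omega_0$. The coefficients of the first two are $(z\psi'-\psi''-\delta\psi)/p$ and $-(z\pa_z-\pa_z^2)(\psi M^\delta)$. The coefficient of the third is $(4\delta/p)(\psi z\omega_0)'$. The terms linear in $\omega-\omega_0$ cancel, and we obtain
\begin{equation}\label{Wlow}
\frac{W}{(\omega-\omega_0)^2}=\Big(\frac1p-\fb\Big)(z\psi'-\psi'')+\fb\,(a^2z^2\psi-2\delta z\psi')-\delta\psi\Big(\frac1p+\fb\Big).
\end{equation}
Here $\fb=(t^{2/p}-1-\frac2p(t-1))/(t-1)^2$ with $t=\omega/\omega_0$. Taylor's formula gives
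\[
\frac{1-\delta}{p^2}\Big(\frac Mm\Big)^\delta\le\fb\le\frac{1-\delta}p,\qquad \fb\,(t-1)^2\gs\min(1,|t-1|)^2 .
\]
Also $|f-M|^2/m\ls m^{-\delta}(\omega-\omega_0)^2$ and $e^2=e^Z(\omega-\omega_0)^2$. We distinguish three ranges, with $Z_0$ small and $Z_1$ large.

If $|Z|\le Z_0$, Lemma \ref{klem} shows that \eqref{Wlow} equals $\delta(z^2-2)+O(\delta\jb z^2(|Z|+a))$.

If $Z_0\le|Z|\le Z_1$, then $\psi\to\psi_0=(e^Z-1-Z)/(1-e^{-Z^2/2})$ as $a\to0$. Thus \eqref{Wlow} approaches $(1-\fb)Z\psi_0'+\fb Z^2\psi_0$ with $\fb\in[e^{-Z^2/2},1]$. This is affine in $\fb$. Its values at the endpoints are $Z(e^Z-1)$ and $Z^2\psi_0$, both positive.

If $Z\ge Z_1$, then $\psi\approx e^Z$ and $z\psi'\approx Ze^Z$. If $Z\le-Z_1$, then $\psi\approx z\psi'\approx|Z|m^{-\delta}$. In both cases $|\psi''|+\delta\psi\ls\delta z\psi'\ls\delta Z^2\psi$. Hence \eqref{Wlow} is $\gs z\psi'+\fb Z^2\psi\gs|Z|(e^Z+m^{-\delta})+\fb Z^2e^Z$.

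These bounds give \eqref{W1}--\eqref{W3} for $f\le m$.

\emph{Step 2: $f>m$.} Direct computation gives
\[
\cW[h-\alpha f]=\frac{az-a^2-\delta}p(g-N^2)-\alpha_0\xi z(f-M)+\frac{4\delta}p\Big(1+az-\frac{pz^2}2\Big)Ne .
\]
Moreover $|\cW[\Gamma^0]|\ls a^3\jb zm$. Since $\jb z^4M\ls m<f$, it follows that
\[
W=\xi z(g-\alpha_0f)+O\big(\delta(1+a|z|)(f+g)\big).
\]
For $|z|\ge L_0$ outside $\mathcal S$, inequality \eqref{good} applies and gives \eqref{W1}. On $\mathcal S$, and for $|z|\le L_0$, all terms are $O(\delta f^{5/4})$; on $\mathcal S$ we use $a|z|\le2\delta\log f$.

For \eqref{W3}, write $h-\alpha f=(h-M^\delta e^{az}f)-\chi f$. The first part gives \eqref{Wlow} with $\psi=e^{az}$. The part $\chi f$ and $\Gamma^0$ contribute $O(a^3)$, while $(\omega-\omega_0)^2\gs1$ for bounded $z$.

\emph{Step 3.} By the mass constraint, every unit interval contains a point where $f\le\sqrt{2\pi}$. Hence $\gamma^2\ls1+\cJ/\delta$ for $z\le1/a$. On $\mathcal S$ we have $g\ge f^{1/2}$. So the negative terms in \eqref{W1} and \eqref{W2} integrate to $O(\delta(1+\cJ/\delta)^{1/2})$. This proves the proposition when $\cJ/\delta$ exceeds a large constant.

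Otherwise $f$ is bounded for $|z|\le1/a$ and on $\mathcal S$. As $f\ge e^{|z|/(2a)}$ on $\mathcal S$, that set is empty for small $a$. Suppose the proposition fails along a sequence with $a\to0$ and $\kappa\to0$. By \eqref{W1} and \eqref{W3},
\[
\cD\ls\int_{|z|\le L_0}(\omega-\omega_0)^2\ls1 .
\]
Along a subsequence, $\sqrt\cD\to s\ge0$ and $(\omega-\omega_0)/\sqrt\cD\to\phi\ne0$ locally uniformly, and
\begin{equation}\label{contra}
\int\big(4(1-\bar\kappa)\phi'^2+(z^2-2)\phi^2\big)dz\le0 .
\end{equation}
By \eqref{b1}, the mass constraint passes to the limit. With $N=e^{-z^2/4}$ it reads $\int(2N\phi+s\phi^2)=0$, and $N+s\phi\ge0$.

Consequently the component of $\phi$ along $N$ is no longer than its orthogonal component. Indeed, it vanishes if $s=0$. If $s>0$, then $N+s\phi$ has the same norm as $N$ and makes an angle at most $\pi/2$ with it. The operator $-4\pa_z^2+z^2$ has ground state $N$ and eigenvalues $2,6,\dots$. So $\int(4\phi'^2+z^2\phi^2)\ge4\int\phi^2$. Since $\bar\kappa<1/2$, this contradicts \eqref{contra}.
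\end{proof}

For dense pairs we need a cruder bound. With $U=0$ and any $f\ge0$,
\begin{equation}\label{crude}
\int\xi z(g-\alpha_0f)\,dz\ge\kappa\delta\int\jb z(f+g)\,dz-C\delta\Big(1+\int(1+\log_+f)g\,dz\Big).
\end{equation}
For $|z|\le1$ this follows from $|g-\alpha_0f|\ls(f+g)(a+\delta|\log f|)$. For $|z|\ge1$ we use \eqref{good} where it applies. Elsewhere there are two possibilities. If $z>0$, then $f\le e^{-z/(2a)}$ and all terms are $O(\delta e^{-z})$. If $z<0$, then $a|z|\le2\delta\log f$. In that case either $g\le f/2$ and the integrand is $\gs a|z|f$, or all terms are $O(\delta g\log f)$.

\section{Oscillation and concentration in space}\label{s4}

\subsection{Hypocoercivity}
Let $S$ be the odd function vanishing at infinity with $S'=K_1-\boldsymbol\delta$. Then $S$ and $S^2/K_1$ are integrable. Let $\beta\ge0$ be smooth, even, of integral one, and supported in $\ell_0/2\le|z|\le\ell_0$. Here $\ell_0\le1$ is a small absolute constant. Put $b(z)=\beta(z)/z$ and $\Psi(\gamma,\tau)=\gamma^2\tau^2/(\gamma^2+\tau^2)$, and define
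\[
C_1=\iint S(x-x')\iint b(v-v')\Psi\big(\gamma(x,v),\gamma(x',v')\big)\,dvdv'dxdx' .
\]

\begin{proposition}\label{hypo}
We have $|C_1|\ls\int G\,dx$ and $\frac d{dt}C_1\le-\kappa O+C\av D$.
\end{proposition}

\begin{proof}
The first claim follows from $\Psi\le\gamma^2$. Write $D(x)=\int K(x-y)D(x,y)dy$, $\gamma=\gamma(x,\cdot)$ and $\tau=\gamma(x',\cdot)$.

\emph{Transport.} Let $\mathsf B(\gamma,\tau)=\iint\beta(v-v')\Psi(\gamma(v),\tau(v'))\,dvdv'$. Transport contributes
\[
-\frac12\iint K_1(x-x')\big[\mathsf B(\gamma,\gamma)+\mathsf B(\tau,\tau)-2\mathsf B(\gamma,\tau)\big]dxdx' .
\]
With $d=\gamma-\tau$, the bracket equals $\iint\beta(v-v')\,\mathsf a\,d(v)d(v')$. Here $\mathsf a\in[0,1]$ is the mean of $\Psi_{\gamma\tau}=8\gamma^3\tau^3/(\gamma^2+\tau^2)^3$ over the rectangle with sides $[\tau(v),\gamma(v)]$ and $[\tau(v'),\gamma(v')]$. Thus
\[
2\mathsf a\,d(v)d(v')\ge\mathsf a\,d(v)^2-|d(v)-d(v')|^2 .
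\]
Write $\gamma=N_U+e$ and $\tau=N_{U'}+e'$, allowing vacuum states, with $\|e\|^2\le D(x)$ and $\|e'\|^2\le D(x')$. By symmetry assume $\eta(U')\le\eta(U)$, and normalize $U$. The case where both are vacuum is trivial.

Let $|v|\le1$. If $e$ and $e'$ are small at both $v$ and $v'$, then $\mathsf a\gs1$. If not, $d(v)^2$ is bounded by a multiple of the sum of their squares at these points. By \eqref{gauss} the bracket is therefore at least
\[
(\kappa-C\ell_0^2)\|N_U-N_{U'}\|^2-C(\|e\|^2+\|e'\|^2),
\]
with $\kappa$ and $C$ independent of $\ell_0$. Fixing $\ell_0$, we obtain the contribution $-\kappa O+C\av D$.

\emph{Collisions.} By symmetry and \eqref{mean}, they contribute
\[
2\iiint S(x-x')K(x-y)\,\cL(\tau)\,dxdx'dy,\qquad \cL(\tau)=\int\cC_{c(x,y)}\big[b(\cdot-v')\Psi(\gamma,\tau(v'))\big]dv' .
\]
Since $\int S=0$, we may replace $\cL(\tau)$ by $\cL(\tau)-\cL(\gamma)$. Put $z=v-c(x,y)$. The collision term for $g$ is
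\[
g_{vv}-\frac{\delta g_v^2}{pg}+\pa_v\big((z-2\xi)g\big)+(2\delta-az)g .
\]
Integrating by parts gives $\cL=\iint I\,dvdv'$, with $I=-A_0\gamma_v^2+(A_1+zA_2)\gamma^2$. The $A_i$ are bounded, vanish for $|v-v'|>1$, and are rational in $\tau(v')^2/\gamma(v)^2$. With $\Upsilon(s)=\min(s,1/s)$ they satisfy
\[
|\gamma\pa_\gamma A_i|\ls1,\qquad \gamma|\pa_\tau A_i|+\gamma^2|\pa_\gamma\pa_\tau A_i|\ls\Upsilon(\tau/\gamma).
\]
For dense pairs this already gives $|\cL|\ls D(x,y)$.

For other pairs normalize $U=U(x,y)$ and write $\cD=D(x,y)$. As $\cL$ vanishes when $\gamma=N$, we may subtract from $I$ its value at $N$. Where $|e|>N/2$ the difference is $O(\fd)$. Where $|e|\le N/2$ it is $O(e_v^2)+I_1$, with
\[
|I_1|\ls\jb zN\sqrt\fd,\qquad|\pa_\tau I_1|\ls\jb z\sqrt\fd\;\Upsilon(\tau/N(v)).
\]
Since $|\pa_v\log N|\approx|z|$ for $|z|\ge1$, we have $\int_{|v-v'|\le1}\jb z^2\Upsilon(s/N(v))^2dv\ls\jb{v'}$ uniformly in $s>0$. Cauchy--Schwarz now yields
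\[
|\cL|\ls\cD+\sqrt\cD,\qquad|\cL(\tau)-\cL(\gamma)|\ls\cD+\sqrt\cD\,\|\jb z^{1/2}(\gamma-\tau)\| .
\]
Choose $y'$ with $D(x',y')\le D(x')$. If $(x',y')$ is not dense and $|U(x',y')|\le1$, then the last norm is $\ls\|\gamma-\tau\|+\sqrt{\cD+D(x')}$ by \eqref{gauss}. Otherwise that same quantity is $\gs1$, and we use the bound on $|\cL|$. In all cases, before normalization,
\[
|\cL(\tau)-\cL(\gamma)|\ls D(x,y)+D(x')+\sqrt{D(x,y)}\,\|\gamma-\tau\| .
\]
Young's inequality and $S^2/K_1\in L^1$ conclude the proof.
\end{proof}

\subsection{Concentration}
This subsection is needed only in case (N). Put $\varrho=e^{-\bar R(y)}f(x,v)$ and
\[
\cB(x,y)=\int_{\varrho\ge\Lambda^{1/2}}g\log\varrho\,dv .
\]
In case (L) we set $\cB=0$ and $C_2=0$.

\begin{proposition}\label{blob}
There are a functional $C_2$ with $|C_2|\ls\int G\,dx$, and a quantity $\mathsf G\ge0$, such that
\[
\frac d{dt}C_2\le-\mathsf G+C\av X,\qquad\av\cB\ls a^{10}\big(\mathsf G+\av X+O\big).
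\]
\end{proposition}

\begin{proof}
Choose the following kernels.
\begin{itemize}
\item $K_0$ is a probability density supported in $[-1,1]$, and is bounded.
\item $S_0$ is odd, supported in $[-1,1]$, and $S_0'+\boldsymbol\delta$ is bounded.
\item $b_0$ is smooth, odd and compactly supported, with $zb_0\ge0$ and $b_0(z)=z$ for $|z|\le1$.
\end{itemize}
Let $H=g\,(1-\theta(2\varrho\Lambda^{-1/4}))$ and
\[
C_2=\iiint K_0(x-y)S_0(x-x')\iint b_0(v-v')\,H\,\frac{f(x',v')}{\bar\rho(y)}\,dvdv'dxdx'dy .
\]
The bound on $C_2$ holds because $\int_{|x'-y|\le2}\rho(x')dx'\ls\bar\rho(y)$. The Dirac mass in $S_0'$ contributes $-\mathsf G_0$ to $dC_2/dt$, where
\[
\mathsf G_0=\iint K_0(x-y)\iint(v-v')b_0(v-v')\,H\,\frac{f(x,v')}{\bar\rho(y)}\,dvdv'dxdy\ge0 .
\]
To compute the other terms, let the variable $y$ move with velocity $v$, and normalize $\bar U(y)$. Then $|(\pa_t+v\pa_y)\log\bar\rho|\ls|v|+\varpi$, where $\varpi=K*\int|v|f\,dv$. Also, for $|x'-x|\le1$,
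\[
|v-\tilde u(x')|\ls\int K(x-y')|v-\bar u(y')|\,dy' .
\]
So the other terms are bounded by the $K_0(x-y)$-integral of
\[
\int_{\varrho\ge\Lambda^{1/4}/2}\Big(\gamma_v^2+g\Big(\jb v+\varpi+\int K(x-y')|\bar u(y')|dy'\Big)\Big)dv .
\]
On this set $\gamma_v^2+\jb v(f+g)\ls\fd$, and \eqref{du} handles the last term.

It remains to bound $\varpi g$. Where $g\ge fe^{a\varpi/8}$, we have $\varpi\ls|v|+a\log\varrho$. Elsewhere $\varpi g\le\varpi e^{a\varpi/8}f$. Since $\bar u(y)=0$, velocities $v\ge\varpi/4$ carry a first moment $\gs\varpi$ when $\varpi\ge1$; indeed the same holds for $v\ge\varpi/(4\sqrt{2\pi})$ with any $\varpi$. We use the latter threshold, and accordingly replace $a\varpi/8$ by $a\varpi/24$ in the dichotomy. Then \eqref{right} gives $\varpi e^{a\varpi/24}\ls1+X(y)$. The $K_0$-average of the mass of $f$ on our set is $\ls\min(1,X(y))$, so this part is $\ls X(y)$. Altogether,
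\[
\frac d{dt}C_2\le-\mathsf G_0+C\av X+Ca\cB_0,\qquad\cB_0=\iint K_0(x-y)\int_{\varrho\ge\Lambda^{1/4}}g\log\varrho\,dvdxdy .
\]

Take $v$ with $\varrho\ge\Lambda^{1/4}$, and let $\ell=\varrho^{-1/4}$ and $e=\gamma-\bar N$. If $e(v')\ge e(v)/2$ for all $|v'-v|\le\ell$, then the $v'$-integral in $\mathsf G_0$ is $\gs g\varrho\ell^3=g\varrho^{1/4}$. Otherwise $g(v)\ls\ell\int_{|v'-v|\le1}e_v^2\,dv'$. Hence $\cB_0\ls\Lambda^{-1/32}(\mathsf G_0+\av X)$. The first inequality follows with $\mathsf G=\mathsf G_0/2$.

For the second, let $|y'-x|\le1$, and let $\varrho'$ be the ratio $\varrho$ formed with $y'$. Then $\varrho\ls\jb{x-y}^n\varrho'$. If $\varrho\ge\Lambda^{1/2}$, either $\varrho'\ge\varrho^{1/2}$, or $\varrho^{1/2}\ls\jb{x-y}^n$. In the latter case $\log\varrho\ls a^{10}\jb{x-y}^{1/2}$. Thus
\[
\av\cB\ls\cB_0+a^{10}\iint K_1(x-y)\|\gamma(x)-\bar N(y)\|^2dxdy\ls\cB_0+a^{10}\big(O+\av X\big).\qedhere
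\]
\end{proof}

\section{The uniform estimate}\label{s5}

\subsection{A moving frame}
The evolution of $\bar u$ involves second moments, which $X$ does not control. We use a bounded substitute. With $\bar f=K*f$, define $\hat u(y)$ and $q(y)$ by
\[
\int\bar f\tanh(v-\hat u)\,dv=0,\qquad q=\frac1{\bar\rho}\int\bar f\cosh^{-2}(v-\hat u)\,dv .
\]
Let $q_0$ be the value of $q$ at a Maxwellian. Let $\vartheta\in[0,1]$ be a smooth function of $q$, equal to $1$ for $q\ge q_0/2$ and to $0$ for $q\le q_0/4$. Put $\hat U=(\bar R,\hat u)$, with associated $\hat M,\hat w,\hat\eta$. Define
\[
X^*(y)=\iint K(x-y)\big(K(x-y')+K(y-y')\big)\big(X(x,y)+X(x,y')\big)dxdy' .
\]
Then $X(y)\le X^*(y)$ and $\int X^*dy\ls\av X$.

Call $y$ \emph{good} if $X^*\le\kappa\bar\eta$, for a fixed small $\kappa$. At good points \eqref{b1} gives
\begin{equation}\label{goodpt}
\vartheta=1,\qquad|\hat U-\bar U|^2\ls X/\bar\eta\ll1 .
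\end{equation}
At the other points $\bar\eta\ls X^*$.

\begin{lemma}\label{frame}
On the support of $\vartheta$ we have
\begin{gather}
\hat\eta\jb{\hat u-\bar u}\ls\bar\eta+X,\label{f1}\\
\iint K(x-y)K(x-y')\big(\hat\eta+G(x)\big)\Delta(y,y')\,dxdy'\ls X^*,\label{f2}\\
\hat\eta\,\big(|(\pa_t+\hat u\pa_y)(\hat U,\vartheta)|+|\pa_y(\hat U,\vartheta)|\big)\ls\sqrt{\bar\eta X^*}+X^* .\label{f3}
\end{gather}
\end{lemma}

\begin{proof}
A fixed fraction of the mass of $\bar f$ lies within $O(1)$ of $\hat u$. By Jensen's inequality,
\begin{equation}\label{jensen}
\hat\eta\ls K*\int_{|v-\hat u|\le C}g\,dv .
\end{equation}
With \eqref{b1} this gives \eqref{f1}. With \eqref{du} and $K*K\ls K$ it gives \eqref{f2}.

Next we claim $\hat w\int\jb{v-\hat u}\bar f\,dv\ls\bar\eta+X$. If $\hat u\le\bar u$, this follows from $\hat w\le\bar w$, \eqref{b1} and \eqref{f1}. If $\hat u>\bar u$, write
\[
\int|v-\hat u|\bar f\,dv=2\int(v-\hat u)_+\bar f\,dv+\bar\rho(\hat u-\bar u)
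\]
and use \eqref{right} and \eqref{f1}.

Since $q\ge q_0/4$, the implicit function theorem reduces \eqref{f3} to a bound on $\hat w\int\zeta(v-\hat u)\,\pa\bar f\,dv$. Here $\pa$ is $\pa_y$ or $\pa_t+\hat u\pa_y$, and $\zeta$ is $1$, $\tanh$ or $\cosh^{-2}$. We have
\[
(\pa_t+\hat u\pa_y)\bar f=-(v-\hat u)K'*f+\pa_v\big(\bar f_v+(v-\bar u)\bar f\big)-\pa_v K*\big((\tilde u-\bar u(y))f\big).
\]
Consider $\pa_y\bar f$ and the first two terms on the right. They vanish when $f$ is replaced by $\bar M(y)$. So at good points they contribute $\ls\sqrt{\bar\eta X}$ by \eqref{b1}. At other points they contribute $\ls\bar\eta+X\ls X^*$, by the claim and \eqref{f1}.

The last term contributes at most
\[
C\int K(x-y)\,\mathsf n(x)\,|\tilde u(x)-\bar u(y)|\,dx,\qquad \mathsf n=\hat w\int fe^{-|v-\hat u|}dv\ls\min(\hat w\rho,\hat\eta+G).
\]
In case (N), use \eqref{f2} and Cauchy--Schwarz. In case (L), use $\rho(u-\bar u)=\int(v-\bar u)(f-\bar M)dv$ and \eqref{b1} at good points, and $|u-\bar u|\le2u_*$ at the others.
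\end{proof}

\subsection{The corrected entropy}
Define
\[
\Theta(x,v)=\int K(x-y)\,\vartheta(y)\big(\Gamma^{\hat U(y)}(f(x,v),v)-\Gamma^{\hat U(y)}(\hat M(y,v),v)\big)\,dy .
\]
By \eqref{Gam} and \eqref{jensen}, $\iint|\Theta|\ls a^3\int G\,dx$.

\begin{proposition}\label{bal}
There is $\mathsf E\ge0$ with $\int\mathsf E\,dx\ls a^{1/2}\delta\av X$ such that
\[
\pa_t\!\int(h+\Theta)dv+\pa_x\!\int v(h+\Theta)dv\le\mathsf E+\int K(x-y)\big(C\delta\cB-\kappa\delta(D+F)-\alpha_0\xi\bar wj\big)dy .
\]
\end{proposition}

\begin{proof}
\emph{Motion of the frame.} Move $\pa_x$ from $K(x-y)$ to the variable $y$. This produces the derivative $\pa_t+v\pa_y$, at fixed $f$, of $\vartheta(\Gamma^{\hat U}(f)-\Gamma^{\hat U}(\hat M))$. With $z=v-\hat u$, we have by \eqref{Gam}
\[
\nabla_{\hat U}\big(\Gamma^{\hat U}(f)-\Gamma^{\hat U}(\hat M)\big)=-\hat\eta\,\chi(z)M(z)\,(1,z)+O\big(a^3\hat w\jb z^3\min(|f-\hat M|,m_{\hat U})\big).
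\]
The vector $(\pa_t+v\pa_y)\hat U$ is affine in $z$. So the first term integrates to zero in $v$, by \eqref{chi}. By \eqref{b2} and \eqref{f3}, what remains is at most
\[
Ca^3\big(\sqrt{\bar\eta X^*}+X^*\big)\min\big(1,\sqrt{\cD(f(x)|\hat U)/\hat\eta}\big).
\]
Its integral against $K(x-y)dx$ is $\ls a^3X^*(y)$. At good points this uses \eqref{goodpt} and \eqref{b3}.

\emph{Collisions.} Since $\cC_c$ is affine in $c$, \eqref{mean} shows that collisions contribute
\[
\int K(x-y)\Big(\cC_{c(x,y)}[h+\vartheta\Gamma^{\hat U}]+\vartheta\,(\tilde u(x)-c(x,y))\int\Gamma_v^{\hat U}dv\Big)dy .
\]
The second term vanishes in case (L). In case (N), the integral $\int\Gamma^{\hat U}_vdv$ vanishes at $f=\hat M$. So it is $\ls a^3\min(\hat\eta,\sqrt{\hat\eta\cD(f|\hat U)})$. By \eqref{f2}, the second term has total integral $\ls a^3\int X^*$.

It remains to show, for each pair, that
\begin{equation}\label{pair}
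-\cC_c[h+\vartheta\Gamma^{\hat U}]-\alpha_0\xi\bar wj\ge\kappa\delta(D+F)-C\delta\cB-Ca^{1/2}\delta\big(X(x,y)+X^*(y)\big).
\end{equation}

\emph{Pairs that are not dense.} Write $U=U(x,y)$ and $w=w(U)$. If $y$ is good and $|U-\bar U|\le1/2$, we use \eqref{p1}, noting that $\eta(U)|U-\hat U|^2\ls X(x,y)+X(y)$. Otherwise
\[
\eta(U)+\vartheta\hat\eta\jb{c-\hat u}\ls X(x,y)+X^*(y),
\]
and we use \eqref{p2} and the bound on $\cR(U)$. Either way, Proposition \ref{coer} gives
\[
-\cC_c[h+\vartheta\Gamma^{\hat U}]-\alpha_0\xi wj\ge\kappa\delta D-Ca^3\big(X(x,y)+X^*(y)\big).
\]
In case (L), $j=0$ and this is \eqref{pair}. In case (N) we must add $\alpha_0\xi(w-\bar w)j$. Let $l=\log(\rho(x)/\bar\rho(y))$.

If $|l|\le a^{-1/2}$, then $|w-\bar w|\ls\delta|l|w$ and $\eta(U)l^2\ls a^{-1}X(x,y)$. By \eqref{b1}, the added term is $O(a^{1/2}\delta X(x,y))$.

If $l<-a^{-1/2}$, the added term is at least $\kappa aF-Ca\bar wj_+$. Split $\int(v-\bar u)_+f$ at $v-\bar u=a^{-2}$ and use \eqref{right}. This gives $\bar wj_+\ls a^{10}(\bar\eta+G)\ls a^{10}X(x,y)$.

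\emph{Dense pairs.} Normalize $\bar U(y)$. By \eqref{coll},
\[
-\cC_0[h]-\alpha_0\xi j=\frac{4\delta}{p^2}\int e^{av}\omega_v^2\,dv-\frac{a^2+\delta}pG+\int\xi v(g-\alpha_0f)\,dv .
\]
By \eqref{p2} with $\omega_0=0$, \eqref{f1} and \eqref{crude}, the left-hand side of \eqref{pair} is at least
\[
\kappa\delta D-C\delta\Big(1+\int(1+\log_+f)g\,dv\Big)-Ca^3X(y).
\]
Here $D\ge\rho\gs\Lambda$. The part of the integral where $f\ge\Lambda^{1/2}$ is $\ls\cB$. Splitting the rest at $|v|=1/a$, we bound it by $Ca^{-1/2}(aD+a^{-1}\Lambda^{p/2})\ls a^{1/2}D$. As $F=0$ for dense pairs, \eqref{pair} follows.
\end{proof}

\subsection{Conclusion of the estimate}\label{s53}

\begin{theorem}\label{unif}
Under the assumptions of Theorem \ref{main} there is $a_0>0$ with the following property. For $0<|a|\le a_0$, uniformly in $\e$ and in the rescaled variables,
\[
\e\sup_{t\le T/\e}\int G\,dx+\e\int_0^{T/\e}\big(\av X+O+\av\cB\big)dt\le C(a,T).
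\]
\end{theorem}

\begin{proof}
Put $\mathcal F_a=\iint(h+\Theta)\,dxdv+\kappa_1\delta C_1+a^3C_2$. For small $a$, $\mathcal F_a\approx\int G\,dx$. The term $\bar wj$ in Proposition \ref{bal} integrates to zero by \eqref{mean}. Choose $\kappa_1$ small, and then $a$ small. Lemma \ref{pairs} and Propositions \ref{hypo}, \ref{blob} and \ref{bal} give, without the force,
\[
\frac d{dt}\mathcal F_a\le-\kappa\delta\big(\av X+O+\av\cB\big).
\]

We now add the force. Conservation of mass gives $|E|\le C_*$, where $C_*$ denotes constants depending on $V,\iota,\mu$ and $a$. The force adds $\e(p\mu+a(E-\mu v))g$ to the derivative of $g$ along characteristics.

In $C_1$ and $C_2$, derivatives of the kernels in $v-v'$ meet only the difference of two forces, which is bounded on their support. In $\Theta$, the force adds $O(\e(C_*+\mu|\hat u|))$ to $\pa_t(\hat U,\vartheta)$. We bound this term and the direct action on $f$ by \eqref{Gam} and \eqref{jensen}. In total, the force adds to $d\mathcal F_a/dt$ at most
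\[
\e\iint\big(C_*-\mu\xi v+Ca^2\mu|v|\big)g\,dxdv .
\]
Sum over $a$ and $-a$. Since $-\xi v\sinh(av)+Ca^2|v|\cosh(av)\le C_*\cosh(av)$ for small $a$, the sum is at most $C_*\e(\mathcal F_a+\mathcal F_{-a})$. By \eqref{data} and H\"older's inequality, $\e\mathcal F_{\pm a}(0)$ is bounded for small $a$. Gr\"onwall's lemma finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

We return to the original variables. Constants may now depend on $a$, $T$ and the data. Write
\[
\eta_a=e^{pR+au},\qquad q_a=(u+\xi)\eta_a,\qquad R=\log(\rho/\sqrt{2\pi}),
\]
and let $\bar\eta_a,\bar q_a$ be their values at $\bar U$. Put $L=\log^2(1/\e)$. The letter $Y$ denotes nonnegative functions with $\|Y\|_{L^1((0,T)\times\T)}\ls\e L^C$. By Theorem \ref{unif}, $X$, $X^*$, the density of $O$ and $\|\gamma-\bar N\|^2$ are of this type. By the triangle inequality, so is $(K_{1,\e}*\bar\eta-C\bar\eta)_+$, where $K_{1,\e}$ is the rescaled $K_1$.

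\subsection{Approximate entropy pairs}

\begin{lemma}\label{apx}
Let $0<|a|<a_0$. There are $r>1$ and functions $\mathcal G_a,\mathcal Q_a$, bounded in $L^\infty(0,T;L^1)$, such that $\pa_t\mathcal G_a+\pa_x\mathcal Q_a$ is a bounded family of measures, $|\mathcal G_a|+|\mathcal Q_a|\ls\e^{-1/r}$, and
\[
|\mathcal G_a-\bar\eta_a|+|\mathcal Q_a-\bar q_a|\le L^{-2}\bar\eta_a+Y_a,\qquad|\bar q_a|\le L\bar\eta_a+Y_a .
\]
\end{lemma}

\begin{proof}
Let $p_0=p(a_0)$ and $r=p_0/p$. As $\xi$ increases with $a$, we have $g\le(f^{p_0}e^{a_0|v|})^{1/r}e^{-2s|v|}$ for some $s>0$. So $\int e^{s|v|}g\,dv$ is bounded in $L^\infty(0,T;L^r)$. H\"older's inequality applied to $\bar\rho\le\int(v-\bar u+1)_+\bar f\,dv$ gives $\bar\eta_a\ls K_\e*G$ for $a>0$, and similarly for $a<0$. Together with \eqref{jensen}, these bounds show that the contributions of $|v|$, $|\bar u|$ or $|\hat u|$ exceeding $L/2$ are of type $Y$.

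We next rewrite the term $\bar wj$ in Proposition \ref{bal}, working for a moment in the rescaled variables. Put $j_1=\bar wj\,\one_{\{X(x,y)\le\bar\eta(y)\}}$. By \eqref{b1},
\[
|\bar wj-j_1|\ls X(x,y),\qquad |j_1|\ls\min\big(\bar\eta,\sqrt{\bar\eta X(x,y)}\big).
\]
By \eqref{mean}, $\int K(x-y)\bar wj\,dy$ equals $\pa_xQ_1$ up to a term of $L^1$ norm $\ls\av X$, where
\[
Q_1(x)=\iint K(x'-y)j_1(x',y)\big(\one_{x'<x}-\one_{y<x}\big)dx'dy .
\]
Only $|x'-y|\ge|x-y|$ contributes. Since $n\ge8$, Cauchy--Schwarz gives $|Q_1|\ls K_1*\min(\bar\eta,\sqrt{\bar\eta X})$.

Let $(\mathcal G_a,\mathcal Q_a)$ be the convolution with $K_\e$ of
\[
\Big(\int(h+\Theta)dv,\ \int v(h+\Theta)dv+\alpha_0\xi Q_1\Big),
\]
multiplied by $p/\|N_0\|^2$. By Proposition \ref{bal} and Theorem \ref{unif}, $\pa_t\mathcal G_a+\pa_x\mathcal Q_a$ is bounded above by a bounded family in $L^1$; the force terms are bounded in $L^1$ by the moment estimate. Its total integral is bounded too, so it is bounded as a measure.

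The $L^r$ bound gives the supremum bound. Finally, \eqref{b1}, \eqref{b2} and \eqref{Gam} bound the differences from $(\bar\eta_a,\bar q_a)$ by $CL(\sqrt{\bar\eta_aY}+Y)$. Young's inequality gives the stated form.
\end{proof}

\subsection{The commutation relation}
The pair $(\bar\eta_{a_0},\bar\eta_{-a_0})$ is bounded in $L^1$. Along a subsequence it generates a Young measure $\nu_{t,x}$ on $[0,\infty)^2$, whose averages we denote by $\langle\cdot\rangle_\nu$. The open quadrant parametrizes the states $(R,u)$, and we call the two axes the \emph{vacuum}. For $|a|<a_0$, $\eta_a$ is a product of positive powers of the two coordinates, of total degree $p/p_0<1$. So $\eta_a$ and $q_a$ are continuous and sublinear, and vanish on the vacuum. Their weak limits in $L^1$ are given by $\nu$.

Take nonzero $a<a'$ in $(-a_0,a_0)$. Differentiate $\iint S(x-y)\mathcal G_a(x)\mathcal G_{a'}(y)\,dxdy$ in time, with the unscaled kernel $S$. This gives
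\[
\Big|\iint(\mathcal G_a\mathcal Q_{a'}-\mathcal G_{a'}\mathcal Q_a)\,dxdt\Big|\le C .
\]
Where $Y_a\le L^{-2}\bar\eta_a$ and $Y_{a'}\le L^{-2}\bar\eta_{a'}$, the integrand is $(\xi'-\xi+O(1/L))\bar\eta_a\bar\eta_{a'}$. On the complement it is $O(L^3\e^{-1/r}(Y_a+Y_{a'}))$ for some $r>1$, which tends to zero in $L^1$. There $\bar\eta_a\bar\eta_{a'}$ also tends to zero in measure. Hence $\langle\eta_a\eta_{a'}\rangle_\nu\in L^1$.

For $|a|<a'<a''<a_0$ we have $\eta_a^2+q_a^2\ls1+\eta_{a'}\eta_{a''}+\eta_{-a'}\eta_{-a''}$. Therefore $\langle\eta_a^2+q_a^2\rangle_\nu\in L^1$ as well.

We use the div-curl lemma of \cite{CDM}. It states that if $\mathbf u_k\rightharpoonup\mathbf u$ and $\mathbf v_k\rightharpoonup\mathbf v$ in $L^2$, the products $\mathbf u_k\cdot\mathbf v_k$ are equi-integrable, and $\operatorname{div}\mathbf u_k$ and $\operatorname{curl}\mathbf v_k$ converge in $(W_0^{1,\infty})^*$, then $\mathbf u_k\cdot\mathbf v_k\to\mathbf u\cdot\mathbf v$ in distributions.

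Truncate $(\bar\eta_a,\bar q_a)$ at a height that tends to infinity slowly enough. The squares of the truncated fields are then equi-integrable. By Lemma \ref{apx}, these fields differ from $(\mathcal G_a,\mathcal Q_a)$ by $o(1)$ in $L^1$. So their divergences are compact in $(W_0^{1,\infty})^*$. Applying the lemma, we obtain for almost every $(t,x)$
\begin{equation}\label{tartar}
(\xi'-\xi)\langle\eta_a\eta_{a'}\rangle_\nu=\langle\eta_a\rangle_\nu\langle q_{a'}\rangle_\nu-\langle\eta_{a'}\rangle_\nu\langle q_a\rangle_\nu .
\end{equation}
This holds first for rational $a,a'\in(0,a_0)$, and then for all of them by dominated convergence.

\subsection{Reduction of the Young measure}

\begin{proposition}\label{red}
Let $\nu$ be a probability measure with $\eta_a,q_a\in L^2(\nu)$ which satisfies \eqref{tartar} for all $a,a'\in(0,a_0)$. Then $\nu$ is a Dirac mass or is concentrated on the vacuum.
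\end{proposition}

\begin{proof}
Assume that $\nu$ charges the open quadrant. Use $\xi$, which ranges over an interval $I\subset(0,1)$, as the parameter. With the Riemann invariants $r_\pm=R\pm u$,
\[
\eta_\xi=\exp\Big(\frac{r_+}{2(1-\xi)}+\frac{r_-}{2(1+\xi)}\Big).
\]
Put $\phi_\xi=\eta_\xi/\langle\eta_\xi\rangle_\nu$ and $\lambda(\xi)=\langle q_\xi\rangle_\nu/\langle\eta_\xi\rangle_\nu$. Then \eqref{tartar} reads
\[
\frac{\lambda(\xi)-\lambda(\xi')}{\xi-\xi'}=\langle\phi_\xi\phi_{\xi'}\rangle_\nu .
\]
The right-hand side is a continuous positive semidefinite kernel, so $\lambda\in C^1(I)$.

By Loewner's theorem \cite{Don}, a $C^1$ function with this property extends to a Pick function which is holomorphic on $\Omega=\mathbb C\setminus(\R\setminus I)$. Hence there are $\beta_0\ge0$ and a measure $\pi\ge0$ on $\R\setminus I$, with $\int(1+t^2)^{-1}d\pi<\infty$, such that
\[
\langle\phi_\xi\phi_{\xi'}\rangle_\nu=\beta_0+\int\frac{d\pi(t)}{(t-\xi)(t-\xi')} .
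\]
The vectors $(\sqrt{\beta_0},(t-\xi)^{-1})\in\mathbb C\oplus L^2(\pi)$, $\xi\in I$, thus have the same scalar products as the $\phi_\xi$. The resulting isometry, extended by zero on the orthogonal complement, continues $\phi_\xi$ to a holomorphic map $\Omega\to L^2(\nu)$. On bounded subsets of $\Omega$ its norm is $O(1/|\operatorname{Im}\xi|)$.

Let $A$ be a compact set of non-vacuum states with $\nu(A)>0$. The function $\phi_\xi/\eta_\xi$ is constant on $A$ for $\xi\in I$, hence for all $\xi\in\Omega$. This constant $\mathsf c(\xi)$ is holomorphic, positive on $I$, and therefore independent of $A$. Take $\xi=1-1/(2\zeta)$ with $\operatorname{Im}\zeta\ge1$. Then
\[
|\mathsf c(\xi)|\le C_A|\zeta|^2\sup_Ae^{-r_+\operatorname{Re}\zeta}.
\]
Suppose that $r_+$ is not $\nu$-almost everywhere constant off the vacuum. Then there are such sets on which $r_+\ge r_0+s$ and $r_+\le r_0-s$ respectively, with $s>0$. Using the first for $\operatorname{Re}\zeta\ge0$ and the second for $\operatorname{Re}\zeta\le0$, we get
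\[
|\zeta^{-2}e^{r_0\zeta}\mathsf c(\xi)|\le Ce^{-s|\operatorname{Re}\zeta|}\qquad(\operatorname{Im}\zeta\ge1).
\]
A bounded holomorphic function on a half-plane with this decay on the boundary has a divergent logarithmic integral, so it vanishes identically. This contradicts $\mathsf c>0$ on $I$.

The same argument near $\xi=-1$ shows that $r_-$ is constant. So $\nu$ charges a single non-vacuum state, with some mass $\mathsf m>0$. Then \eqref{tartar} gives $\mathsf m=\mathsf m^2$.
\end{proof}

\subsection{Passage to the limit}
By Proposition \ref{red}, $(\bar\rho,\bar\rho\bar u)$ converges in measure to some $(\rho,\rho u)$. The bounds on $\bar\eta_{\pm a_0}$ then give $\bar M\to\rho(2\pi)^{-1/2}e^{-(v-u)^2/2}$ in $L^1$ with every polynomial weight. We have $|f-\bar M|^pe^{av}\le|\gamma^2-\bar N^2|$, and $\|\gamma-\bar N\|^2$ is of type $Y$ for both signs of $a$. This proves the convergence of $f^\e$. By Theorem \ref{unif}, $\jb vf^\e\log f^\e$ converges in $L^1$ as well. The field $E^\e$ is bounded and converges in $L^1(0,T;L^\infty)$.

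Put $\mathsf s=f\log(\sqrt{2\pi}f)+v^2f/2$. The chain rule gives
\begin{align*}
\pa_t\!\int\mathsf s\,dv+\pa_x\!\int v\mathsf s\,dv&=\int\big(Ev-\mu(v^2-1)\big)f\,dv\\
&\quad-\frac1\e\int K_\e(x-y)\Big(\int\frac{(f_v+(v-c)f)^2}f\,dv+cj\Big)dy ,
\end{align*}
where $c=c(x,y)$. The collision term in the momentum equation is $-\e^{-1}\int K_\e(x-y)j\,dy$. In case (L), $j=0$, and we can pass to the limit at once.

In case (N), \eqref{mean} shows that $cj$ integrates to zero. Since $j^2/\rho(x)$ is bounded by the inner dissipation integral, we get
\[
\iiint K_\e(x-y)\frac{j^2}{\rho(x)}\,dxdydt\ls\e .
\]
Moreover $|\bar u|\ls\log(1/\e)$, because $\bar\rho\gs\e^{n-1}$ and $\bar\eta_{\pm a_0}\ls1/\e$. When testing against a smooth $\varphi$, \eqref{mean} lets us replace $\varphi(x)$ by $\varphi(x)-\varphi(y)$. By Cauchy--Schwarz, the terms containing $j$ and $cj$ are then $O(\sqrt\e\log(1/\e))$.

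For a Maxwellian, $\int\mathsf s\,dv=\mathcal E$, $\int v\mathsf s\,dv=(\mathcal E+\rho)u$ and $\int(v^2-1)f\,dv=\rho u^2$. So the limit satisfies \eqref{euler} with the stated datum, and it satisfies \eqref{ent}.

Finally, $\int\mathsf s\,dv\ge\mathcal E(\rho^\e,\rho^\e u^\e)$, and $\mathcal E$ is convex in $(\rho,\rho u)$. Hence every weak limit of the initial kinetic entropy density is at least $\mathcal E|_{t=0}$. Under the last assumption of the theorem their integrals agree, so they are equal. This gives \eqref{ent} with its initial term and completes the proof of Theorem \ref{main}. \qed

\end{document}
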